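\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\bE}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\tri}{|\!|\!|}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{A short proof of quantum diffusion\\ for the Anderson model in the scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on $\bZ^d$, $d\ge3$, with an i.i.d.\
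potential of strength $\lambda$, on the scales $x\sim\lambda^{-2-\kappa/2}$,
$t\sim\lambda^{-2-\kappa}$. Erd\H os, Salmhofer and Yau showed that for small
$\kappa>0$ and any $\ell^2$ initial state the expected Wigner distribution
converges, as $\lambda\to0$, to a solution of a heat equation. We give a short
proof without Feynman graphs. An integration by parts at a single site gives
a scalar equation for the average of two resolvents. Positivity and
Scheff\'e's lemma then turn its solution at fixed energies into the limit at
fixed times. The proof needs five moments of the potential and covers
$\kappa<1/8$; the original range in $d=3$ is $\kappa<1/9800$.
\end{abstract}

\section{Introduction}

Let $\psi_t=e^{-itH}\psi_0$ be the solution of the random Schr\"odinger equation
\begin{equation}\label{sch}
 i\partial_t\psi_t=H\psi_t,\qquad H=H_0+\lambda V,\qquad \psi_0\in\ell^2(\bZ^d),
\end{equation}
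where $d\ge3$ and $\lambda>0$ is small. The kinetic energy
$H_0=-\frac12\Delta$ acts in momentum space as multiplication by
\[
 e(p)=\sum_{j=1}^d\big(1-\cos 2\pi p_j\big),\qquad p\in\bT^d=\bR^d/\bZ^d .
\]
The potential is $(V\psi)(x)=v_x\psi(x)$, with real i.i.d.\ variables $v_x$ such that
\begin{equation}\label{mom}
 \bE v_x=0,\qquad \bE v_x^2=1,\qquad \bE|v_x|^5<\infty .
\end{equation}

For $t\sim\lambda^{-2}$ the averaged phase space density follows a linear
Boltzmann equation \cite{Sp,EY,Ch}. Erd\H os, Salmhofer and Yau \cite{ESY}
reached the times $t\sim\lambda^{-2-\kappa}$, at which the number of collisions
diverges, and derived the heat equation. Their proof classifies and estimates
the graphs of a Duhamel expansion of growing order. It relies on their two
papers on the continuum model \cite{ESYI,ESYII} and on a four denominator
estimate for the level surfaces of $e$, proved in \cite{ES}. Another graphical
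proof for the continuum was given by Hern\'andez \cite{H1}.

The work closest to ours is that of Black, Drogin and Hern\'andez \cite{BDH2};
see also the lecture notes \cite{H2} and the extension to block models in
\cite{Fu}. For Gaussian potentials they replace graphs by self-consistent
equations for the resolvent. Their results hold with high probability, include
$d=2$, and reach $\kappa<2/9$ in $d=3$. For the dynamics, however, they obtain
time averaged bounds on the spreading and no scaling limit. We know of no proof
of the theorem of \cite{ESY} other than the original one.

We take the following ideas from earlier work. From \cite{BDH2} comes the
strategy for the resolvent: bound it in $\ell^4$ by comparison with the free
resolvent at distance about $\lambda^2$ from the real axis, deduce that its
entries concentrate, renormalize by its expected diagonal entry, and close an
equation for two resolvents. That equation is a form of the $T$-equation of
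\cite{EKYY}. Norm bounds on the potential between two free weights go back to
\cite{Bo,SSW}, and \cite{BDH1} points out that they follow from matrix
concentration. Approximate integration by parts is a standard tool for random
matrices \cite{KKP}. The trace per unit volume and its positive correlation
measures are standard in transport theory \cite{SBB}.

Two observations make the proof short.

(i) {\it Positivity replaces the inversion of the Laplace transform.} After
polarization, a Fourier mode of the expected Wigner distribution is, up to a
damping factor and a small error, the Fourier transform of a nonnegative
function of two energies whose integral is known exactly. By Scheff\'e's lemma
it suffices to find the pointwise limit of this function. Thus we need no time
average, no uniformity in the energy, and no estimate near the band edges or
the critical energies.

(ii) {\it Everything happens at one site.} Under the trace per unit volume only
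the variable $v_0$ is integrated by parts, so a general distribution is as easy
as a Gaussian. The result is one linear equation for one number. Its error is
controlled by the variance of an entry of a single resolvent; no concentration
estimate for products of resolvents is needed.

No result on random Schr\"odinger operators is quoted in the proof. Beyond
textbook analysis we use the matrix Bernstein inequality, the Efron--Stein
inequality and van der Corput's lemma. Each is stated where it is applied.

\section{Statement of the main result}

\subsection{Notations}

We write $\wh\psi(p)=\sum_xe^{-2\pi ip\cdot x}\psi(x)$. A bounded function $a$
on $\bT^d$ is identified with the Fourier multiplier with matrix
$a_{yz}=\int a(p)e^{2\pi ip\cdot(y-z)}\rd p$. The $\ell^r$ norm is
$\|\cdot\|_r$, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm on
$\ell^2$. The unit vector at $x$ is $\delta_x$, and $P_x$ is the projection onto it.

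An energy $E\in(0,2d)\setminus2\bZ$ is called {\it regular}; these are the
noncritical values of $e$. For $h\in L^1(\bT^d)$ and almost every $E$ put
\[
 [h](E)=\int h(p)\,\delta(e(p)-E)\,\rd p,\qquad \Phi=[1],\qquad
 \langle h\rangle_E=\frac{[h](E)}{\Phi(E)},\qquad (\Pi h)(p)=\langle h\rangle_{e(p)} .
\]
Then $\int[h]\,\rd E=\int h\,\rd p$. At regular energies $\Phi$ is positive,
and $[h]$ is continuous or smooth if $h$ is. The map $\Pi$ is a contraction on
$L^1$, and on $L^2$ it is the orthogonal projection onto the functions of
$e(p)$. The collision rate and the diffusion matrix are
\begin{equation}\label{D}
 \nu(E)=2\pi\Phi(E),\qquad
 D_{ij}(E)=\frac{\langle\sin 2\pi p_i\,\sin 2\pi p_j\rangle_E}{\nu(E)} .
\end{equation}

The Wigner distribution and its rescaling are
\[
 W_\psi(x,p)=2^d\sum_{y+z=2x}e^{2\pi ip\cdot(y-z)}\ov{\psi(y)}\psi(z),\qquad
 W^\e_\psi(X,p)=\e^{-d}W_\psi(X/\e,p),
\]
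where $x\in(\bZ/2)^d$. We test against Schwartz functions $\cO$ on $\bR^d\times\bT^d$:
\[
 \langle\cO,W^\e_\psi\rangle=(\e/2)^d\sum_{X\in(\e\bZ/2)^d}\int\cO(X,p)W^\e_\psi(X,p)\,\rd p .
\]

\subsection{Main theorem}

Throughout the paper
\[
 \e=\lambda^{2+\kappa/2},\qquad \eta=\lambda^{2+\kappa},\qquad t=T/\eta .
\]

\begin{theorem}\label{main}
Let $d\ge3$ and $0<\kappa<1/8$, and assume \eqref{mom}. Let
$\psi_0\in\ell^2(\bZ^d)$ and $\rho=|\wh\psi_0|^2$. For almost every
$E\in(0,2d)$ let $f$ solve
\begin{equation}\label{heat}
 \partial_Tf(T,X,E)=\nabla_X\cdot D(E)\nabla_Xf(T,X,E),\qquad
 f(0,X,E)=\delta(X)\langle\rho\rangle_E .
\end{equation}
Then for every Schwartz function $\cO$,
\begin{equation}\label{lim}
 \lim_{\lambda\to0}\bE\langle\cO,W^\e_{\psi_t}\rangle
 =\iint\cO(X,p)f(T,X,e(p))\,\rd X\rd p
\end{equation}
uniformly for $T$ in compact subsets of $(0,\infty)$. More precisely, for each
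$T_0<\infty$ we have, uniformly in $T\in[0,T_0]$,
\begin{equation}\label{unif}
 \bE\langle\cO,W^\e_{\psi_t}\rangle
 =\iint\cO(X,p)f(T,X,e(p))\,\rd X\rd p+\cB(\lambda^{-\kappa}T)+o(1),
\end{equation}
where
\[
 \cB(\theta)=\int\cO(0,p)\,e^{-\theta\nu(e(p))}(\rho-\Pi\rho)(p)\,\rd p .
\]
\end{theorem}

Since $\cB(\theta)\to0$ as $\theta\to\infty$ by dominated convergence,
\eqref{unif} implies \eqref{lim}.

\medskip

{\it Remarks.} (i) Theorem 2.1 of \cite{ESY} is the case $d=3$,
$\kappa<1/9800$, under the additional assumptions $\bE v_x^3=\bE v_x^5=0$ and
$\bE v_x^6<\infty$. Its printed statement needs the following two corrections.

(ii) The initial value is printed there as $\delta(X)[\rho](E)$. Conservation
of mass forces the normalized average $\langle\rho\rangle_E$, which is also what
the computation in Section 10 of \cite{ESY} produces.

(iii) The limit \eqref{lim} is stated there to be uniform on $[0,T_0]$. But at
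$T=0$ the left side equals $\int\cO(0,p)\rho(p)\rd p$, because the momentum has
not yet spread over the energy shell. The term $\cB$ describes this initial
relaxation. By \eqref{unif}, the limit \eqref{lim} is uniform on $[0,T_0]$ if
and only if $\cB\equiv0$. This holds, for example, if $\cO$ depends only on
$X$, or if $\psi_0=\delta_0$.

\section{Preparations}

\subsection{Covariant operators}

Call a random operator $X=X(v)$ {\it covariant} if its norm is bounded
uniformly in $v$ and $X_{y+x,z+x}(v)=X_{yz}(v_{\,\cdot\,+x})$ for all $x,y,z$.
Covariant operators form a $*$-algebra. It contains the multipliers, the
bounded potentials of the form $h(v_x)$, and the continuous functions of its
self-adjoint elements. Define
\[
 \tau(X)=\bE X_{00},\qquad \|X\|_\tau^2=\tau(X^*X)=\bE\|X\delta_0\|^2 .
\]
For a multiplier, $\tau(a)=\int a\,\rd p$ and $\|a\|_\tau=\|a\|_{L^2}$. By
stationarity $\tau$ is a trace:
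\[
 \tau(XY)=\sum_x\bE X_{0x}Y_{x0}=\sum_x\bE X_{-x,0}Y_{0,-x}=\tau(YX).
\]
In particular $\|X^*\|_\tau=\|X\|_\tau$, and therefore
\begin{equation}\label{ideal}
 \|AXB\|_\tau\le\sup_v\|A\|\;\|X\|_\tau\;\sup_v\|B\| .
\end{equation}

Let $U_q$ be multiplication by $e^{2\pi iq\cdot x}$. Then $U_q\delta_0=\delta_0$
and $U_q^{-1}a(p)U_q=a(p+q)$. We set
\[
 H^q=U_q^{-1}HU_q=e(p+q)+\lambda V .
\]
Write $\cO(X,p)=\int_{\bR^d}e^{2\pi i\xi\cdot X}a_\xi(p)\,\rd\xi$, so that
$\int\|a_\xi\|_\infty\rd\xi<\infty$. Inserting this in the definition of the
Wigner distribution gives
\begin{equation}\label{wig}
 \langle\cO,W^\e_\psi\rangle=\int_{\bR^d}\langle\psi,U_{\e\xi/2}\,a_\xi\,U_{\e\xi/2}\,\psi\rangle\,\rd\xi .
\end{equation}
Consequently, uniformly in $\e$,
\begin{equation}\label{cont}
 |\langle\cO,W^\e_\psi\rangle-\langle\cO,W^\e_\phi\rangle|
 \le C_\cO\,(\|\psi\|+\|\phi\|)\,\|\psi-\phi\| .
\end{equation}

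\subsection{Truncation}\label{sec:trun}

The two explicit terms on the right of \eqref{unif} are linear in $\rho$ and
bounded by $2\|\cO\|_\infty\|\rho\|_{L^1}$. By \eqref{cont} and unitarity, it
is therefore enough to prove \eqref{unif} for $\psi_0$ in a dense set. We
assume from now on that $\wh\psi_0$ is bounded.

Next we truncate the potential. Let $H',H''$ have bounded potentials
$v_x'=h'(v_x)$, $v_x''=h''(v_x)$. The vector $\psi_0$ is the multiplier
$\wh\psi_0$ applied to $\delta_0$, so Duhamel's formula and \eqref{ideal} give
\begin{equation}\label{duh}
 \big(\bE\|e^{-itH'}\psi_0-e^{-itH''}\psi_0\|^2\big)^{1/2}
 \le\lambda t\,\|\wh\psi_0\|_\infty\big(\bE|v_0'-v_0''|^2\big)^{1/2}.
\end{equation}
This remains true for $H'=H$. Indeed, take
$v'_x=v_x{\bf 1}(|v_x|\le n)$ and let $n\to\infty$. Then $H'\to H$ on the core
of finitely supported vectors, so the unitary groups converge strongly.

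Let $v''_x$ be $v_x{\bf 1}(|v_x|\le\frac12\lambda^{-3/4})$, centered and
normalized to variance one. The discarded part of $v_x$ has second moment
$O(\lambda^{9/4})$ by \eqref{mom}, hence $\bE|v_0-v''_0|^2=O(\lambda^{9/4})$.
The right side of \eqref{duh} is then $O(T_0\lambda^{1/8-\kappa})=o(1)$. By
\eqref{cont} we may replace $v$ by $v''$. Thus from now on the law of $v_x$
depends on $\lambda$, and
\begin{equation}\label{bdd}
 \bE v_x=0,\qquad \bE v_x^2=1,\qquad \bE|v_x|^3\le C,\qquad |v_x|\le\lambda^{-3/4}.
\end{equation}

\subsection{Renormalization}\label{sec:ren}

For nonreal $w$ let $m(w)=\int(e(p)-w)^{-1}\rd p$. The next lemma, proved in
the Appendix, contains the estimates we need on $H_0$.

\begin{lemma}\label{free}
(i) The function $\Phi$ is bounded. On each open half plane
$|m(w)-m(w')|\le C|w-w'|^{1/2}$. At a regular energy the boundary values
$m_\pm=m(E\pm i0)$ are complex conjugate and $m_+-m_-=i\nu(E)$.

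(ii) Let $0<\gamma<\frac12$, $E\in[0,2d]$ and $Q=|H_0-E-i\gamma|^{-1/2}$. Then
\[
 \|Q\|\le\gamma^{-1/2},\qquad \|Q\|_{2\to4}\le C\gamma^{-1/8},\qquad
 \|Q\|_{2\to\infty}=\|Q\delta_0\|\le C|\log\gamma|^{1/2}.
\]
\end{lemma}

Fix a regular energy $E$ and a constant $C_0$. We call $z$ {\it admissible} if
\[
 |\re z-E|\le C_0\lambda^2,\qquad |\im z|=\eta .
\]
Constants, and the required smallness of $\lambda$, may depend on $E$ and $C_0$
in any way. To an admissible $z$ and $q\in\bR^d$ we associate
\begin{equation}\label{GM}
 G=(H^q-z)^{-1},\qquad g=\tau(G),\qquad w=z+\lambda^2g,\qquad M=(e(p+q)-w)^{-1}.
\end{equation}
The imaginary parts of $z$ and $g$ have the same sign, so $|\im w|\ge\eta$. The
resolvent identity reads
\begin{equation}\label{res}
 G=M-M(\lambda V+\lambda^2g)G .
\end{equation}
Multipliers in $C^1(\bT^d)$ will be measured by
\[
 \tri a\tri=\|a\|_\infty+\lambda^3\|\nabla a\|_\infty .
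\]
This norm is translation invariant and $\tri ab\tri\le\tri a\tri\,\tri b\tri$.
Since $\eta\ge\lambda^3$, we have $\tri M\tri\le C/|\im w|$. Finally we put
\[
 L=|\log\lambda|,\qquad K=L^5\lambda^{-\kappa}.
\]
As $\kappa<1/8$, we have $\lambda^{1/2}K^4\to0$ and $\lambda^3K^5=o(\eta)$.

\section{The proof of the Main Theorem \ref{main}}

The argument consists of three statements, each of which is deduced from the
one before.

\begin{theorem}[A priori bounds]\label{apriori}
There is an event $\Omega$, determined by $(v_x)_{x\ne0}$, with
$\bP(\Omega^c)\le e^{-cL^3}$ and the following property. On $\Omega$, for every
value $v_0\in[-\lambda^{-3/4},\lambda^{-3/4}]$, every $G$ as in \eqref{GM} and
all $a,b$ with $\tri a\tri,\tri b\tri\le1$,
\begin{equation}\label{ap}
 \|aGb\,\delta_0\|_2\le CK\lambda^{-1},\qquad
 \|aGb\,\delta_0\|_4\le CK\lambda^{-1/4},\qquad
 \|aGb\,\delta_0\|_\infty\le CK .
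\end{equation}
Moreover,
\begin{equation}\label{var}
 \Var\,(Gb)_{00}\le C\lambda K^4 .
\end{equation}
\end{theorem}

Now take two admissible parameters $z_1,z_2$. Let $G_1,g_1,w_1,M_1$ be
associated to $(z_1,q)$, and $G_2,g_2,w_2,M_2$ to $(z_2,-q)$. For a given
multiplier $a$ define
\[
 Y(b)=\lambda^2\tau(G_1aG_2b),\qquad I(b)=\lambda^2\int M_1M_2\,b\;\rd p .
\]

\begin{theorem}[The ladder equation]\label{ladder}
For admissible $z$ with $\im z=\pm\eta$,
\begin{equation}\label{g}
 g=m_\pm+O(\lambda K^5).
\end{equation}
If $\tri a\tri,\tri b\tri\le C$, then
\begin{equation}\label{lad}
 Y(b)=I(ab)+Y(1)I(b)+O(\lambda^{1/2}K^4).
\end{equation}
\end{theorem}

For the third statement fix $\xi\in\bR^d$, let $q=\e\xi/2$, and set
\[
 F_t(b,a)=\tau\big(\bar b\,e^{itH^q}a\,e^{-itH^{-q}}\big),\qquad
 \Gamma(E)=4\pi^2\,\xi\cdot D(E)\xi .
\]

\begin{theorem}[Diffusion and relaxation of a Fourier mode]\label{mode}
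For fixed bounded $a,b$, uniformly in $T\in[0,T_0]$,
\begin{equation}\label{F}
 F_t(b,a)=\int\bar b\,\Big(e^{-T\Gamma(e(p))}\,\Pi a
 +e^{-\lambda^{-\kappa}T\nu(e(p))}(a-\Pi a)\Big)\rd p+o(1).
\end{equation}
\end{theorem}

{\it Proof of Theorem \ref{main} using Theorem \ref{mode}.}
For $\psi=\psi_t$ the integrand in \eqref{wig} equals
\[
 \langle U_{-q}\psi_0,\;e^{itH^q}a_\xi\,e^{-itH^{-q}}U_q\psi_0\rangle .
\]
For fixed $\xi$ we have $U_{\pm q}\psi_0\to\psi_0$ in $\ell^2$. For covariant
$X$, cyclicity gives
$\bE\langle\psi_0,X\psi_0\rangle=\tau(\ov{\wh\psi_0}X\wh\psi_0)=\tau(\rho X)$.
Hence the expected integrand is $F_t(\rho,a_\xi)+o(1)$. By \eqref{F} and the
symmetry of $\Pi$, this is
\[
 \int a_\xi\Big(e^{-T\Gamma(e(p))}\,\Pi\rho
 +e^{-\lambda^{-\kappa}T\nu(e(p))}(\rho-\Pi\rho)\Big)\rd p+o(1).
\]
The supremum of the error over $T\in[0,T_0]$ tends to zero for each $\xi$ and
is at most $C\|a_\xi\|_\infty$. So we may integrate in $\xi$ by dominated
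convergence. Since
\[
 \int e^{2\pi i\xi\cdot X}f(T,X,E)\,\rd X=e^{-T\Gamma(E)}\langle\rho\rangle_E,
 \qquad \int a_\xi(p)\,\rd\xi=\cO(0,p),
\]
the result is \eqref{unif}. $\;\;\Box$

\section{A priori bounds: Proof of Theorem \ref{apriori}}

Conjugation by $U_q$ only translates $a$ and $b$, so we may take $q=0$. Let $Q$
be as in Lemma \ref{free} with $\gamma=\lambda^2L^4$, and let
$\Lambda=\{x\in\bZ^d:|x|\le\lambda^{-7}\}$.

\subsection{The good event}

The matrix Bernstein inequality \cite[Theorem 1.4]{Tr} states that if $X_j$ are
finitely many independent centered Hermitian $n\times n$ matrices with
$\|X_j\|\le R$ and $\|\sum_j\bE X_j^2\|\le S$, then
\[
 \bP\Big(\big\|\sum_jX_j\big\|\ge r\Big)\le2n\exp\Big(-\frac{r^2/2}{S+Rr/3}\Big).
\]
Apply it to the rank one operators $X_x=\lambda v_xQP_xQ$,
$x\in\Lambda\setminus\{0\}$. They act on the span of the vectors $Q\delta_x$,
which has dimension at most $C\lambda^{-7d}$. By \eqref{bdd} and Lemma \ref{free},
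\[
 \|X_x\|\le C\lambda^{1/4}L,\qquad
 \sum_x\bE X_x^2\le\lambda^2\|Q\delta_0\|^2Q^2\le CL^{-3}.
\]
Thus $\Omega=\{\|\sum_xX_x\|\le\frac14\}$ has the required probability. The
site $0$ adds an operator of norm at most $C\lambda^{1/4}L$, so on $\Omega$ we have
$\|Q\lambda V{\bf 1}_\Lambda Q\|\le\frac12$ for every allowed $v_0$. As
$Q(H_0-E-i\gamma)Q$ is unitary, it follows that on $\Omega$
\begin{equation}\label{coer}
 \|Q^{-1}u\|\le2\,\|Q(H_0+\lambda V{\bf 1}_\Lambda-E-i\gamma)u\|
 \qquad\mbox{for all }u\in\ell^2 .
\end{equation}
Because $\|G\|\le\lambda^{-3}$, every quantity that we estimate on $\Omega$ is
bounded everywhere by a fixed power of $1/\lambda$. Hence $\Omega^c$
contributes less than any power of $\lambda$ to its expectation. We use this
without further comment.

\subsection{Proof of (\ref{ap})}

Let $\phi=b\,\delta_0$, $u=G\phi$ and $N=\|Q^{-1}u\|$. Then
\begin{equation}\label{ueq}
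 (H_0+\lambda V{\bf 1}_\Lambda-E-i\gamma)u
 =\phi+(z-E-i\gamma)u-\lambda V{\bf 1}_{\Lambda^c}u .
\end{equation}
To bound the last term let $\chi(x)=\min(|x|,\lambda^{-7})$. We have
$\|[H_0,\chi]\|\le d$ and $\|\chi\phi\|\le\|\nabla b\|_\infty\le\lambda^{-3}$.
Therefore $\chi u=G\chi\phi+G[H_0,\chi]u$ has norm at most $C\lambda^{-6}$, and
$\|{\bf 1}_{\Lambda^c}u\|\le C\lambda$. This gives
$\|Q\lambda V{\bf 1}_{\Lambda^c}u\|\le C$. Also $\|Q\phi\|\le CL^{1/2}$ and
$|z-E-i\gamma|\le2\gamma$. So \eqref{coer} and \eqref{ueq} yield
\[
 N\le CL^{1/2}+4\gamma^{1/2}\|u\| .
\]
In the other direction, $(H-z)u=\phi$ implies
\[
 \eta\|u\|^2=|\im\langle\phi,u\rangle|\le\|Q\phi\|\,N\le CL^{1/2}N .
\]
The two inequalities together give $N\le CL^{1/2}\gamma/\eta=CKL^{-1/2}$. Since
$a$ commutes with $Q$, we have $\|au\|_r\le\|Q\|_{2\to r}N$. Now \eqref{ap}
follows from Lemma \ref{free}(ii).

\subsection{Proof of (\ref{var})}

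Let a superscript $x$ indicate that $v_x$ is replaced by an independent copy
$v_x'$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} states that
$\Var Z\le\frac12\sum_x\bE|Z-Z^x|^2$ for a square integrable function $Z$ of
independent variables. It extends to countably many variables by martingale
convergence. For $Z=(Gb)_{00}$ the resolvent identity gives
$Z-Z^x=\lambda(v'_x-v_x)G_{0x}(G^xb)_{x0}$. Hence
\begin{align*}
 \Var Z&\le\frac{\lambda^2}4\sum_x\bE\,(v_x-v'_x)^2\big(|G_{0x}|^4+|(G^xb)_{x0}|^4\big)\\
 &=\frac{\lambda^2}4\sum_x\bE\,(1+v_x^2)\big(|G_{0x}|^4+|(Gb)_{x0}|^4\big)\\
 &=\frac{\lambda^2}4\,\bE\,(1+v_0^2)\big(\|G\delta_0\|_4^4+\|\bar b\,G^*\delta_0\|_4^4\big).
\end{align*}
In the second line we exchanged $v_x$ and $v_x'$ in the term containing $G^x$
and integrated out $v_x'$. In the third we shifted the site $x$ to the origin.
The parameter $\bar z$ of $G^*$ is admissible, so \eqref{ap} bounds the last
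line by $C\lambda K^4$. $\;\;\Box$

\section{Error terms: Proof of Theorem \ref{ladder}}

A prime now denotes the derivative in $v_0$; thus $G'=-\lambda GP_0G$. For
covariant $X$ we have $\tau(VX)=\bE v_0X_{00}$. For any $Z$ that is $C^2$ in
$v_0$, expanding $Z$ and $Z'$ around $v_0=0$ and using \eqref{bdd} gives
\begin{equation}\label{ibp}
 |\bE v_0Z-\bE Z'|\le C\,\bE\sup_{|v_0|\le\lambda^{-3/4}}|Z''| .
\end{equation}
We apply this twice. In both cases $\tri a\tri,\tri b\tri\le C$.

\subsection{One resolvent}

Let $Z=(Gb)_{00}$. Then $Z'=-\lambda G_{00}Z$, and
$Z''=2\lambda^2G_{00}^2Z=O(\lambda^2K^3)$ on $\Omega$. By \eqref{var} and the
Schwarz inequality, $\bE G_{00}Z=g\,\bE Z+O(\lambda K^4)$. So \eqref{ibp} gives
\[
 \tau\big((\lambda V+\lambda^2g)Gb\big)=O(\lambda^3K^4).
\]
The left side is linear in $b$. Using this with $bM$ in place of $b$, we obtain
from \eqref{res} and cyclicity
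\begin{equation}\label{one}
 \tau(Gb)=\int Mb\,\rd p+O\big(\lambda^3K^4/|\im w|\big).
\end{equation}
Taking $b=1$ and using $|\im w|\ge\eta$, we find $g=m(w)+O(\lambda K^5)$. By
\eqref{ap} we have $|g|\le CK$, so $|w-E|\le C\lambda^2K$. Lemma \ref{free}(i)
then gives $m(w)=m_\pm+O(\lambda K^{1/2})$, which proves \eqref{g}.

Since $\nu(E)>0$, it follows that $|\im w|\ge c\lambda^2$, and so
$\tri\lambda^2M\tri\le C$. Returning to \eqref{one} and using \eqref{var}, we conclude that
\begin{equation}\label{loc}
 \bE\,\Big|(Gb)_{00}-\int Mb\,\rd p\,\Big|+\bE\,|G_{00}-g|\le C\lambda^{1/2}K^2 .
\end{equation}

\subsection{Two resolvents}

Let $Z_b=(G_1aG_2b)_{00}$, so that $Y(b)=\lambda^2\bE Z_b$. On $\Omega$,
\[
 |Z_b|\le\|G_1^*\delta_0\|\,\|aG_2b\,\delta_0\|\le CK^2\lambda^{-2}.
\]
The derivative is
\begin{equation}\label{der}
 Z_b'=-\lambda\,(G_1)_{00}\,Z_b-\lambda\,Z_1\,(G_2b)_{00}.
\end{equation}
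Differentiating again, we see that $Z_b''$ is $\lambda^2$ times a sum of six
terms. Each is the product of $Z_b$ or $Z_1$ with two of the entries
$(G_1)_{00}$, $(G_2)_{00}$, $(G_2b)_{00}$. Hence $Z_b''=O(K^4)$ on $\Omega$.

Now apply \eqref{ibp}, and use \eqref{loc} to replace $(G_1)_{00}$ by $g_1$ and
$(G_2b)_{00}$ by $\int M_2b$ in \eqref{der}. After multiplication by $\lambda$,
the first step costs $O(\lambda K^4)$ and the second
$O(\lambda^2\cdot K^2\lambda^{-2}\cdot\lambda^{1/2}K^2)$. Thus
\begin{equation}\label{two}
 \tau\big((\lambda V+\lambda^2g_1)G_1aG_2b\big)
 =-Y(1)\int M_2b\,\rd p+O(\lambda^{1/2}K^4).
\end{equation}
Finally put $\tilde b=\lambda^2M_1b$, so that $\tri\tilde b\tri\le C$. By
\eqref{res} for $G_1$ and cyclicity,
\[
 Y(b)=\tau(G_2\tilde ba)-\tau\big((\lambda V+\lambda^2g_1)G_1aG_2\tilde b\big).
\]
We evaluate the first term by \eqref{loc} and the second by \eqref{two}. Since
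$\int M_2\tilde ba=I(ab)$ and $\int M_2\tilde b=I(b)$, this is \eqref{lad}.
$\;\;\Box$

\section{The main term: Proof of Theorem \ref{mode}}

By \eqref{ideal}, $|F_t(b,a)|\le\|b\|_{L^2}\|a\|_{L^2}$, and the integral in
\eqref{F} obeys the same bound. So we may assume that $a,b$ lie in the space
$\cD$ of smooth functions vanishing near $\{p:e(p)\in2\bZ\}$, which is dense in
$L^2$. This space is invariant under $\Pi$. Call $a\in\cD$ {\it slow} if
$\Pi a=a$ and {\it fast} if $\Pi a=0$. By polarization it suffices to prove
\eqref{F} when $b=a$ is slow or fast, and to show that $F_t(b,a)\to0$ uniformly
when one argument is slow and the other is fast.

\subsection{Positivity}

For $E\in\bR$ define the positive covariant operator
\[
 A^q(E)=\frac1\pi\im\,(H^q-E-i\eta)^{-1}=\frac1\pi\,\frac{\eta}{(H^q-E)^2+\eta^2},
\]
and let
\[
 P_{b,a}(E,\omega)=\tau\big(\bar b\,A^q(E+\omega)\,a\,A^{-q}(E)\big).
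\]
We have $\int e^{\pm itE}A^q(E)\,\rd E=e^{-\eta t}e^{\pm itH^q}$ for $t\ge0$. Hence
\begin{equation}\label{FP}
 e^{-2T}F_t(b,a)=\iint e^{it\omega}P_{b,a}(E,\omega)\,\rd E\rd\omega .
\end{equation}
Cyclicity, and \eqref{FP} at $t=0$, show that
\begin{equation}\label{pos}
 P_{a,a}(E,\omega)=\big\|A^q(E+\omega)^{1/2}a\,A^{-q}(E)^{1/2}\big\|_\tau^2\ge0,
 \qquad \iint P_{a,a}\,\rd E\rd\omega=\|a\|_{L^2}^2 .
\end{equation}
The frequency scale $\sigma$ and the decay rate $\beta$ of $a$ are defined by
\[
 (\sigma,\beta)=(\eta,\;2+\Gamma)\quad\mbox{if $a$ is slow},\qquad
 (\sigma,\beta)=(\lambda^2,\;\nu)\quad\mbox{if $a$ is fast}.
\]

\begin{lemma}\label{point}
Let $a$ be slow or fast. For each regular $E$ and each real $s\ne0$,
\begin{equation}\label{cauchy}
 \lim_{\lambda\to0}\sigma P_{a,a}(E,\sigma s)
 =[\,|a|^2\,](E)\;\frac1\pi\,\frac{\beta(E)}{\beta(E)^2+s^2}.
\end{equation}
\end{lemma}

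We first finish the proof of the theorem. Recall Scheff\'e's lemma: if
$h_n,h\ge0$ have the same finite integral and $h_n\to h$ almost everywhere on
$\{h>0\}$, then
\[
 \int|h_n-h|=2\int(h-h_n)_+\to0
\]
by dominated convergence. Extend the right side of \eqref{cauchy} by zero to all
$E\in\bR$. Its integral over $(E,s)\in\bR^2$ is $\|a\|^2_{L^2}$. In view of
\eqref{pos}, the convergence \eqref{cauchy} therefore holds in $L^1(\bR^2)$.
Substituting $\omega=\sigma s$ in \eqref{FP}, we obtain, uniformly in $t\ge0$,
\[
 e^{-2T}F_t(a,a)=\int|a(p)|^2e^{-\sigma t\beta(e(p))}\,\rd p+o(1).
\]
Multiply by $e^{2T}\le e^{2T_0}$. For slow $a$ we have $\sigma t=T$, and this is
\eqref{F}. For fast $a$ it is \eqref{F} with an extra factor $e^{2T}$ in the
integral. That factor can be dropped by dominated convergence, because
$\sup_{0\le T\le T_0}(e^{2T}-1)e^{-\lambda^{-\kappa}T\nu}\to0$ for each $\nu>0$.

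Now let $a$ be slow and $b$ fast. Since $\eta\ll\e\ll\lambda^2$, the $L^1$
convergence implies
\[
 \iint_{|\omega|>\e}P_{a,a}\to0,\qquad \iint_{|\omega|\le\e}P_{b,b}\to0 .
\]
Positivity gives $|P_{a,b}|=|P_{b,a}|\le(P_{a,a}P_{b,b})^{1/2}$. The Schwarz
inequality on each of the two regions then shows that $\iint|P_{b,a}|\to0$. By
\eqref{FP}, both $F_t(b,a)$ and $F_t(a,b)$ tend to zero uniformly in
$T\in[0,T_0]$. This proves Theorem \ref{mode}. $\;\;\Box$

\subsection{Proof of Lemma \ref{point}}

Fix $E$ and $s$, and write $\nu,\Gamma,\beta$ for their values at $E$. Take the
admissible parameters
\[
 z_1=E+\sigma s+i\eta,\qquad z_2=E\pm i\eta ,
\]
and write $Y^\pm$, $I^\pm$ according to the sign. Expand the two imaginary
parts in $P_{a,a}$. The four terms form two complex conjugate pairs, and we get
\[
 \sigma P_{a,a}(E,\sigma s)=\frac{\sigma}{2\pi^2\lambda^2}\re\big(Y^-(\bar a)-Y^+(\bar a)\big).
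\]
So it is enough to prove
\begin{equation}\label{goal}
 Y^+(\bar a)\to0,\qquad
 \frac{\sigma}{\lambda^2}\,Y^-(\bar a)\to\frac{\nu\,\langle|a|^2\rangle_E}{\beta-is}.
\end{equation}
Using \eqref{lad} first with $b=1$ and then with $b=\bar a$, we find
\begin{equation}\label{solve}
 Y(\bar a)=I(|a|^2)+\frac{\big(I(a)+o(1)\big)\,I(\bar a)}{1-I(1)}+o(1),
\end{equation}
provided that $I(1)\ne1$. This will be seen in each case below.

By \eqref{g},
\begin{equation}\label{w}
 w_1=z_1+\lambda^2m_++o(\eta),\qquad w_2=z_2+\lambda^2m_\pm+o(\eta).
\end{equation}
Thus $(w_j-E)/\lambda^2$ tends to a nonreal limit $\zeta_j$. Here
$\zeta_1=s_0+m_+$ and $\zeta_2=m_\pm$, with $s_0=0$ in the slow case and
$s_0=s$ in the fast case. As $q=o(\lambda^2)$, we have
$M_j=(1+o(1))(e(p)-E-\lambda^2\zeta_j)^{-1}$ uniformly in $p$. Since $\Phi$ is
bounded, it follows that $|I(h)|\le C\|h\|_\infty$ and
\[
 I(h)=\int_\bR\frac{[h](E+\lambda^2y)}{(y-\zeta_1)(y-\zeta_2)}\,\rd y+o(1)\|h\|_\infty .
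\]
For continuous $h$, dominated convergence and the residue theorem give
\begin{equation}\label{I}
 I^+(h)\to0,\qquad
 I^-(h)\to\frac{2\pi i\,[h](E)}{\zeta_1-\zeta_2}=\frac{\nu\,\langle h\rangle_E}{\nu-is_0}.
\end{equation}
By \eqref{solve}, this proves $Y^+(\bar a)\to0$. From now on we take the minus sign.

\medskip

{\it Case 1: $a$ is fast.} By \eqref{I}, $I(\bar a)\to0$ and
$1-I(1)\to-is/(\nu-is)\ne0$. Only the first term of \eqref{solve} survives, and
\eqref{goal} follows from \eqref{I}.

\medskip

{\it Case 2: $a$ is slow.} Now $I(h)\to\langle h\rangle_E$, and we need $1-I(1)$
to order $\lambda^\kappa$. Put
\begin{align*}
 \mu&=w_1-w_2=i\nu\lambda^2+(s+2i)\eta+o(\eta),\\
 k(p)&=e(p+q)-e(p-q)=2\sum_j\sin2\pi q_j\,\sin2\pi p_j .
\end{align*}
Using the identity $\mu M_1M_2=M_1-M_2+kM_1M_2$ twice, we get
\begin{equation}\label{three}
 I(1)=\frac{\lambda^2}{\mu}\big(m(w_1)-m(w_2)\big)
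 +\frac{\lambda^2}{\mu^2}\int k\,(M_1-M_2)\,\rd p+\frac{I(k^2)}{\mu^2}.
\end{equation}
By Lemma \ref{free}(i), $m(w_1)-m(w_2)=i\nu+O(\lambda)$. So the first term is
\[
 1-\frac{(s+2i+o(1))\,\eta}{\mu}=1-\lambda^\kappa\,\frac{2-is+o(1)}{\nu}.
\]
In the second term we use that $k$ is odd, $e$ is even and $|\nabla k|\le C\e$:
\[
 \int kM_1\,\rd p=\int\frac{k(p-q)-k(p)}{e(p)-w_1}\,\rd p=O(\e^2L).
\]
The same holds for $M_2$, so this term is $O(\lambda^{2+\kappa}L)$. In the third
term, $k/\e\to2\pi\sum_j\xi_j\sin2\pi p_j$ uniformly. Hence
$I(k^2)/\e^2\to\nu\Gamma$ by \eqref{I} and \eqref{D}, while
$\e^2/\mu^2=-\lambda^\kappa(\nu^{-2}+o(1))$. Altogether,
\[
 1-I(1)=\lambda^\kappa\;\frac{2+\Gamma-is+o(1)}{\nu}.
\]
Insert this in \eqref{solve} and multiply by $\sigma/\lambda^2=\lambda^\kappa$.
Since $|\langle a\rangle_E|^2=\langle|a|^2\rangle_E$ for slow $a$, we obtain
\eqref{goal}. $\;\;\Box$

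\appendix

\section{Estimates on the free propagator}

{\it Proof of Lemma \ref{free}.} The free kernel factorizes into Bessel functions:
\[
 |(e^{-itH_0})_{x0}|=\prod_{j=1}^d\big|J_{|x_j|}(|t|)\big|,\qquad
 J_n(t)=\frac1\pi\re\int_0^\pi e^{i\varphi(\theta)}\rd\theta,\quad
 \varphi(\theta)=t\sin\theta-n\theta .
\]
Clearly $|J_n|\le1$. We also need the classical bound, for $n\ge0$ and $0<t\ne n$,
\begin{equation}\label{bes}
 |J_n(t)|\le Ct^{-1/2}\alpha^{-1/4},\qquad \alpha=\min(1,|1-n/t|).
\end{equation}
It follows from van der Corput's lemma \cite[Chapter VIII, Proposition 2]{St}:
on any interval, $|\int e^{i\varphi}|\le C/R$ if $\varphi'$ is monotone and
$|\varphi'|\ge R$, and $|\int e^{i\varphi}|\le CR^{-1/2}$ if $|\varphi''|\ge R$.
On $[0,\sqrt\alpha]$ and on $[\pi-\sqrt\alpha,\pi]$ we have
$|\varphi'|\ge t\alpha/2$. These intervals contribute at most
$C\min(\sqrt\alpha,1/(t\alpha))\le Ct^{-1/2}\alpha^{-1/4}$. Between them
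$|\varphi''|\ge ct\sqrt\alpha$, which gives the same bound. This proves \eqref{bes}.

\medskip

(i) By \eqref{bes} with $n=0$, the function
$\int e^{-itE}\Phi(E)\,\rd E=(e^{-itH_0})_{00}$ is $O((1+|t|)^{-3/2})$. So
$\Phi$ is bounded and continuous. In the upper half plane
$m(w)=i\int_0^\infty e^{itw}(e^{-itH_0})_{00}\,\rd t$, and hence
\[
 |m(w)-m(w')|\le C\int_0^\infty\min(1,t|w-w'|)\,t^{-3/2}\,\rd t\le C|w-w'|^{1/2}.
\]
The remaining claims follow from $m(\bar w)=\ov{m(w)}$ and
$\im m(E+i0)=\pi\Phi(E)$.

\medskip

(ii) The bound on $\|Q\|$ is immediate. As $Q$ is a convolution,
\[
 \|Q\|_{2\to\infty}^2=\|Q\delta_0\|^2=\int\frac{\Phi(y)\,\rd y}{|y-E-i\gamma|}\le C|\log\gamma| .
\]
For the $\ell^4$ bound we follow the Tomas--Stein argument. By H\"older's
inequality and \eqref{bes}, for all $S>0$ and all $x$,
\begin{align*}
 \int_S^{2S}|(e^{-itH_0})_{x0}|\,\rd t&\le\sup_n\int_S^{2S}|J_n(t)|^3\,\rd t\\
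 &\le CS^{-3/2}\sup_n\int_S^{2S}\Big(1+\frac{S^{3/4}}{|t-n|^{3/4}}\Big)\rd t\le CS^{-1/2}.
\end{align*}
For $r>0$ decompose
\[
 \frac{2r}{(H_0-E)^2+r^2}=\sum_{S\in2^\bZ}B_S,\qquad
 B_S=\int_{S\le|t|<2S}e^{-r|t|}e^{-it(H_0-E)}\,\rd t .
\]
Then $\|B_S\|_{2\to2}\le2Se^{-rS}$ and $\|B_S\|_{1\to\infty}\le CS^{-1/2}e^{-rS}$.
Riesz--Thorin interpolation gives $\|B_S\|_{4/3\to4}\le CS^{1/4}e^{-rS}$, and
the sum over $S$ is at most $Cr^{-1/4}$. Finally,
\[
 Q^2=\frac2\pi\int_0^\infty\frac{\rd y}{(H_0-E)^2+\gamma^2+y^2}.
\]
Taking $r^2=\gamma^2+y^2$, we conclude that
\[
 \|Q\|_{2\to4}^2=\|Q^2\|_{4/3\to4}\le C\int_0^\infty(\gamma^2+y^2)^{-5/8}\,\rd y
 \le C\gamma^{-1/4}.\qquad\Box
\]

\begin{thebibliography}{99}

\bibitem{BDH1} A. Black, R. Drogin, F. Hern\'andez, {\it Tail bounds for the
Dyson series of random Schr\"odinger equations.} arXiv:2502.02566.

\bibitem{BDH2} A. Black, R. Drogin, F. Hern\'andez, {\it Self-consistent
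equations and quantum diffusion for the Anderson model.} arXiv:2506.06468.

\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, {\it Concentration
Inequalities.} Oxford University Press, 2013.

\bibitem{Bo} J. Bourgain, {\it On random Schr\"odinger operators on $\bZ^2$.}
Discrete Contin. Dyn. Syst. {\bf 8} (2002).

\bibitem{Ch} T. Chen, {\it Localization lengths and Boltzmann limit for the
Anderson model at small disorders in dimension 3.} J. Stat. Phys. {\bf 120} (2005).

\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, {\it Delocalization
and diffusion profile for random band matrices.} Commun. Math. Phys. {\bf 323} (2013).

\bibitem{ES} L. Erd\H os, M. Salmhofer, {\it Decay of the Fourier transform of
surfaces with vanishing curvature.} Math. Z. {\bf 257} (2007).

\bibitem{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, {\it Quantum diffusion for
the Anderson model in the scaling limit.} Ann. Henri Poincar\'e {\bf 8} (2007);
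arXiv:math-ph/0502025.

\bibitem{ESYI} L. Erd\H os, M. Salmhofer, H.-T. Yau, {\it Quantum diffusion of
the random Schr\"odinger evolution in the scaling limit.} Acta Math. {\bf 200} (2008).

\bibitem{ESYII} L. Erd\H os, M. Salmhofer, H.-T. Yau, {\it Quantum diffusion of
the random Schr\"odinger evolution in the scaling limit II. The recollision
diagrams.} Commun. Math. Phys. {\bf 271} (2007).

\bibitem{EY} L. Erd\H os, H.-T. Yau, {\it Linear Boltzmann equation as the weak
coupling limit of a random Schr\"odinger equation.} Comm. Pure Appl. Math.
{\bf 53} (2000).

\bibitem{Fu} H. Fu, {\it Quantum diffusion and the block-size crossover in the
block Anderson model.} arXiv:2611.00598.

\bibitem{H1} F. Hern\'andez, {\it Quantum diffusion via an approximate
semigroup property.} Probab. Math. Phys. {\bf 5} (2024).

\bibitem{H2} F. Hern\'andez, {\it Lecture notes on quantum diffusion and random
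matrix theory.} arXiv:2511.04380.

\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko, L. Pastur, {\it Asymptotic
properties of large random matrices with independent entries.} J. Math. Phys.
{\bf 37} (1996).

\bibitem{SSW} W. Schlag, C. Shubin, T. Wolff, {\it Frequency concentration and
location lengths for the Anderson model at small disorders.} J. Anal. Math.
{\bf 88} (2002).

\bibitem{SBB} H. Schulz-Baldes, J. Bellissard, {\it Anomalous transport: a
mathematical framework.} Rev. Math. Phys. {\bf 10} (1998).

\bibitem{Sp} H. Spohn, {\it Derivation of the transport equation for electrons
moving through random impurities.} J. Stat. Phys. {\bf 17} (1977).

\bibitem{St} E. M. Stein, {\it Harmonic Analysis.} Princeton University Press, 1993.

\bibitem{Tr} J. A. Tropp, {\it User-friendly tail bounds for sums of random
matrices.} Found. Comput. Math. {\bf 12} (2012), 389--434.

\end{thebibliography}

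\end{document}
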